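\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\newtheorem{Example}[equation]{Example}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\inv}{^{-1}}
\newcommand{\ol}{\overline}
\newcommand{\sm}{\smallsetminus}
\newcommand{\del}{\partial}
\newcommand{\id}{\operatorname{id}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\PhiT}{\Phi\mbox{-}T}

\begin{document}

\title[Complexity one actions with arbitrary moment maps]
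{Complete invariants for complexity one Hamiltonian torus actions
with arbitrary moment maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Hamiltonian torus action of complexity one is determined by
its equivariant topology over the moment image, together with periods of the
symplectic form that take into account the ends of the reduced spaces.
No properness, convexity, connectedness or tallness is assumed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout this paper $T$ is a compact torus with Lie algebra $\ft$ and
lattice $\ell=\ker\exp$. A \textbf{Hamiltonian $T$-manifold}
$(M,\omega,\Phi)$ is a symplectic manifold with a $T$-action, effective on
every component, and an invariant map $\Phi\colon M\to\ft^*$ such that
$$ \iota(\zeta_M)\omega=-d\langle\Phi,\zeta\rangle
   \quad\text{for all }\zeta\in\ft. $$
An \textbf{isomorphism} is an equivariant symplectomorphism that intertwines
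the moment maps. All our manifolds have \textbf{complexity one}, which means
that $\dim M=2\dim T+2$. Each component of a reduced space
$\Phi\inv(\alpha)/T$ is then a surface or a point. In the terminology of
Karshon and Tolman, $M$ is a \textbf{complexity one space} if it is connected
and $\Phi$ is proper as a map to a convex open set, and such a space is
\textbf{tall} if none of its reduced spaces is a point.

The main theorem of \cite{KT2} says that a tall complexity one space is
determined by its Duistermaat--Heckman measure and two topological
invariants, its genus and its painting. It builds on the four dimensional
classification \cite{K} and the local theory \cite{KT1}. The values of the
invariants are determined in \cite{KT3}. For spaces that are not tall, see
\cite{KT4,L}.

All of this work assumes that the moment map is proper. That assumption
excludes the circle action on $\C^2$ with weights $1$ and $-1$, the rotation
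of $T^*S^2$, and most invariant open subsets of any example. In complexity
zero, Karshon and Lerman \cite{KL} extended Delzant's theorem \cite{D} to
arbitrary moment maps; there the reduced spaces are discrete. In complexity
one they may be noncompact surfaces of infinite type, with infinitely many
singular points, whose topology changes from one level to the next. When $T$
is trivial, the relevant result is the extension of Moser's theorem \cite{Mo}
by Greene and Shiohama \cite{GrS}. Versions of it for families are due to
Yagasaki \cite{Y} and to Pelayo and Tang \cite{PT}. The latter treat locally
trivial bundles over a compact base that carry a compatible exhaustion.

We prove a uniqueness theorem for \emph{all} Hamiltonian $T$-manifolds of
complexity one. The genus and painting are replaced by the equivariant
homeomorphism type of $M$ over $\ft^*$. The Duistermaat--Heckman measure is no
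longer sufficient, and neither are the areas of all the reduced spaces. They
are replaced by the periods of $\omega$ on cycles that may escape to infinity
through ends of finite area. The theorem also specifies which isotopy classes
of homeomorphisms contain an isomorphism.

The proof has two parts. In Part~I we smooth an equivariant homeomorphism by
local modifications, which require no trivialization of $M/T$. In Part~II we
make Moser's flow complete. The key point there is that cutting off a
primitive without losing nondegeneracy is a convex problem, so that it can be
solved one reduced space at a time. Part~III treats the cases in which the
invariants can be read from $M/T$.

Like \cite{KT2}, this paper concerns uniqueness. Except in an example, we do
not determine which values of the invariants occur.

\section{Statement and proof of the main theorem}

Let $(M,\omega,\Phi)$ and $(M',\omega',\Phi')$ be complexity one Hamiltonian
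$T$-manifolds. A \textbf{$\PhiT$-homeomorphism} is an orientation preserving
equivariant homeomorphism $h\colon M\to M'$ with $\Phi'\circ h=\Phi$. We write
$\ol h$ for the induced map of quotients. A $\PhiT$-diffeomorphism is defined
in the same way. An \textbf{isotopy} is a continuous family, indexed by
$[0,1]$, of maps of the kind under discussion.

An orbit is \textbf{exceptional} if all other nearby orbits in its moment
fiber have strictly smaller stabilizers. This includes orbits that are
isolated in their fibers. The nonexceptional orbits in $\Phi\inv(\alpha)$ fill
a submanifold $Z_\alpha$, which is a torus bundle over the smooth surface
$\Sigma_\alpha=Z_\alpha/T$. Form the topological disjoint unions
$$ q\colon Z=\bigsqcup_\alpha Z_\alpha\longrightarrow
   \Sigma=\bigsqcup_\alpha\Sigma_\alpha , $$
and let $\sigma$ be the area form on $\Sigma$ with $q^*\sigma=\omega|_Z$.
A \textbf{region} is a closed subset of $\Sigma$ that has compact frontier and
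meets only finitely many components. It is \textbf{finite} if it has finite
area, and \textbf{smooth} if it is a subsurface with smooth boundary.

Consider the chain complex whose elements of degree $k$ are the triples
$(e,\gamma,c)$, where $e$ is a singular $k$-chain in $M$, $\gamma$ is a
singular $(k-1)$-chain in $Z$, and $c$ is a locally finite singular $k$-chain
in $\Sigma$ supported in a finite region. The coefficients are real, and
$$ \del(e,\gamma,c)=(\del e+\gamma,\,-\del\gamma,\,\del c-q\gamma). $$
Let $\cH(M)$ be its second homology. Thus a cycle is a compact $2$-chain in
$M$ whose boundary is capped off by pieces of reduced spaces of finite area.
The usual smoothing of simplices shows that smooth chains give the same
homology. (Move each simplex a bounded distance in a complete metric; this
enlarges a finite region only by a compact set.)

\begin{Definition}
The \textbf{period homomorphism} $\per\colon\cH(M)\to\R$ is given on smooth
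cycles by
$$ \per(e,\gamma,c)=\int_e\omega+\int_c\sigma . $$
A $\PhiT$-homeomorphism $h$ \textbf{preserves periods} if $\ol h$ and its
inverse take finite regions to finite regions and $\per'\circ h_*=\per$.
\end{Definition}

Here $\int_c\sigma$ is the integral of the local degree of $c$ against
$\sigma$. This degree is locally integrable, vanishes outside a finite region,
and is locally constant off the support of $q\gamma$. Hence it is bounded
outside a compact set, and the integral converges. Boundaries have period
zero, because $d\omega=0$, $q^*\sigma=\omega|_Z$, and the boundary of a
locally finite $3$-chain has degree zero.

\begin{Theorem}\label{main}
Let $M$ and $M'$ be arbitrary complexity one Hamiltonian $T$-manifolds.
A $\PhiT$-homeomorphism $M\to M'$ is isotopic to an isomorphism if and only if
it preserves periods. In particular, $M$ and $M'$ are isomorphic exactly when
there is a $\PhiT$-homeomorphism between them that preserves periods.
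\end{Theorem}

An end of a surface has \textbf{finite area} if one of its neighborhoods does.

\begin{Corollary}\label{infinite}
Suppose that no component of a reduced space of $M$ or $M'$ has an end of
finite area. Then a $\PhiT$-homeomorphism $h$ is isotopic to an isomorphism if
and only if $h^*[\omega'-\Phi']=[\omega-\Phi]$ in $H^2_T(M;\R)$.
\end{Corollary}

Often it suffices to look at the quotients. The \textbf{label} of an orbit is
its stabilizer together with the isomorphism class of its symplectic isotropy
representation. A \textbf{painted homeomorphism} $M/T\to M'/T$ is a
homeomorphism that respects the maps to $\ft^*$, the labels, and the
orientations of the surfaces $\Sigma_\alpha$. A component of a reduced space
is \textbf{regular} if all its orbits have finite stabilizers.

\begin{Theorem}\label{quotient}
Suppose that $M$ and $M'$ both satisfy the following conditions.
\begin{enumerate}
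\item[(a)] Every component of a reduced space either has at most one end or
has no end of finite area.
\item[(b)] A class in the second cohomology of the quotient, with coefficients
in $\Z$ or $\R$, is zero if it vanishes on every compact regular component of
a reduced space.
\end{enumerate}
Then $M$ and $M'$ are isomorphic if and only if some painted homeomorphism
$M/T\to M'/T$ preserves the area, finite or infinite, of every component of
every reduced space.
\end{Theorem}

For tall complexity one spaces this is the theorem of \cite{KT2}; see
Section~\ref{sec:proper}. The next two examples show what is new without
properness.

\begin{Example}
Let $T=\{\lambda\in(S^1)^n\mid\lambda_1\cdots\lambda_n=1\}$ act on $\C^n$. The
map $(\Phi,z_1\cdots z_n)$ identifies the quotient with $\ft^*\times\C$. For a
lower semicontinuous function $A\colon\ft^*\to(0,\infty]$, consider the open
set
$$ Y_A=\{z\in\C^n\mid\pi\min_j|z_j|^2<A(\Phi(z))\}. $$
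Its reduced space at $\alpha$ is a disc of area $A(\alpha)$. Writing $A$ as a
strictly increasing limit of positive continuous functions and stretching
radially, we get a painted homeomorphism $Y_A/T\to\C^n/T$. Conversely, if
$M/T$ is painted homeomorphic to $\C^n/T$, then the area of its reduced spaces
is lower semicontinuous, by \eqref{area} below. By Theorem~\ref{quotient}, $M$
is isomorphic to exactly one $Y_A$. Lowering $A$ at a single point changes the
isomorphism type but not the Duistermaat--Heckman measure.
\end{Example}

\begin{Example}
For a continuous function $u\colon\R\to\R$, let
$$ M_u=\{(t,s)\mid u(t)<s<u(t)+1\}\times(\R/2\pi\Z)^2, $$
with $\omega=d\lambda$ for $\lambda=t\,d\varphi+s\,d\theta$, and with
$\Phi=t$. Every reduced space is an annulus of area $2\pi$. For smooth $u$
and $u'$, translation in $s$ is a $\PhiT$-diffeomorphism $M_u\to M_{u'}$ that
is symplectic on each reduced space. Nevertheless, $M_u\cong M_{u'}$ if and
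only if
$$ u(t)=\pm u'(t)+mt+k\quad\text{for some }m\in\Z,\ k\in\R . $$
Indeed, let $c$ be a collar of the upper end at level $t$, and lift its
boundary to a loop $\gamma$ with $\varphi$ constant. Then
$\int_c\sigma-\int_\gamma\lambda=2\pi(u(t)+1)$. For the lower end one gets
$-2\pi u(t)$, and adding an orbit to $\gamma$ subtracts $2\pi t$. The
differences of these numbers at two levels are periods, so the condition is
necessary. The converse is given by affine changes of coordinates. Thus
condition (a) cannot be dropped from Theorem~\ref{quotient}.
\end{Example}

Here is how Theorem~\ref{main} follows from the results of Parts I and~II.

\begin{proof}[Proof of Theorem \ref{main}]
Isomorphisms preserve periods, and by Lemma~\ref{invariance} this property
depends only on the isotopy class. So the condition is necessary.

Conversely, suppose that $h$ preserves periods. By
Proposition~\ref{smooth upstairs}, it is isotopic to a
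$\PhiT$-diffeomorphism $g$, which also preserves periods.
Proposition~\ref{find beta} provides a one-form $\beta$ such that
$(\omega,g^*\omega',\beta)$ is balanced (Definition~\ref{balanced}). By
Proposition~\ref{moser}, there is a $\PhiT$-diffeomorphism $k$ of $M$,
isotopic to the identity, with $k^*g^*\omega'=\omega$. Then $g\circ k$ is an
isomorphism isotopic to $h$.
\end{proof}

\section*{Part I: Smoothing}

\section{Local models}\label{sec:models}

This section collects the local facts that we need. Most of them come from
\cite{KT1,KT2}; see also \cite[\S2]{L}.

By the local normal form theorem \cite{GS,Ma}, a neighborhood of an orbit with
stabilizer $H$ is isomorphic to a neighborhood of the central orbit
$\{[t,0,0]\}$ in a model
$$ Y=T\times_H\C^n\times\fh^0,\qquad
   \Phi_Y([t,z,\nu])=\alpha+\Phi_H(z)+\nu . $$
The model is determined by the label and the moment value $\alpha$. Here
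$n=\dim H+1$, and a fixed inner product splits $\ft^*=\fh^*\oplus\fh^0$.
Characters $\rho_1,\dots,\rho_n$ embed $H$ in $(S^1)^n$ as the kernel of
$\lambda\mapsto\prod\lambda_j^{\xi_j}$, where $\xi\in\Z^n\sm\{0\}$ is unique up
to sign. With $x_j=|z_j|^2/2$, the value $\Phi_H(z)$ is the class of $x$ in
$\fh^*=\R^n/\R\xi$.

Let $Q=\C^n/H$, with vertex $o$, so that $Y/T=Q\times\fh^0$. A point of $Q$ is
determined by $x$ and the angle $\vartheta=\sum\xi_j\arg z_j$; the angle is
ignored if $z_j=0$ for some $j$ with $\xi_j\ne0$. On a reduced space, $x$
moves along a line. If we write $dx=\xi\,ds$, then
\begin{equation}\label{area}
\sigma=ds\wedge d\vartheta .
\end{equation}
So compact subsets of reduced spaces have finite area, and the integral over
$\Sigma_\alpha$ of a compactly supported continuous function on $Y/T$ depends
continuously on $\alpha\in\Phi_Y(Y)$.

The stabilizer of $[t,z,\nu]$ is $H\cap(S^1)^J$, where $J=\{j\mid z_j=0\}$,
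and its orbit is exceptional exactly when $\sum_{j\in J}|\xi_j|\ge2$. Hence the
exceptional orbits form a closed set, which is discrete in each reduced space.
Those with $z\neq0$ have stabilizers of dimension less than $\dim H$. The
nonexceptional orbits in a reduced space of $Y$ all have the same label.

We call the model \textbf{tall} if we can take all $\xi_j\ge0$. Then the
moment value $b$ and the monomial $w=\prod z_j^{\xi_j}$ give a homeomorphism
$Y/T\cong\Phi_Y(Y)\times\C$, and the exceptional orbits lie in $\{w=0\}$. The
central orbit is nonexceptional exactly when, up to sign and order, $\xi$ is
the basis vector $e_1$.

Otherwise the model is \textbf{short}. Let $J_+$, $J_-$, $J_0$ be the sets of
indices where $\xi_j$ is positive, negative and zero, and write
$\xi=\xi^+-\xi^-$ accordingly. Each $x$ is uniquely of the form
$$ x=y+s\xi^++s'\xi^-,\qquad s,s'\ge0, $$
where $y\in\R^n_{\ge0}$ has a zero coordinate in $J_+$ and one in $J_-$. The
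reduced spaces are indexed by $y$, $a=s+s'$, and $\nu$. For $a=0$ they are
points. For $a>0$ we identify them with $S^2$, using the height $(s'-s)/a$ and
the longitude $\vartheta$. Only the poles can be exceptional. The north pole
is exceptional exactly when
\begin{equation}\label{pole}
\sum_{j\in J_+,\ y_j=0}\xi_j\ge2 .
\end{equation}
In that case its stabilizer meets $(S^1)^{J_+}$ nontrivially, while that of a
south pole never does. The same holds with the poles interchanged.

In either case, a painted homeomorphism between open subsets of $Y/T$ fixes
each exceptional orbit. Conversely, a homeomorphism over $\ft^*$ is painted if
it preserves the orientations of the fibers and both it and its inverse fix
the exceptional orbits.

Let $h$ be a $\PhiT$-homeomorphism, and use models centered at a point and its
image. A local section of $T\to T/H$ lets us write, near the central orbit,
\begin{equation}\label{form}
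h([t,z,\nu])=[t\,\tau(z,\nu),G_\nu(z),\nu].
\end{equation}
Here $\tau$ is $H$-invariant, and each $G_\nu$ is an $H$-equivariant local
homeomorphism that respects orientations and the moment maps of $H$. Both are
smooth if $h$ is.

\begin{Lemma}\label{labels}
If $h$ is a $\PhiT$-homeomorphism, then $\ol h$ is painted.
\end{Lemma}

\begin{proof}
Let $V$ and $V'$ be the two representations of $H$ on $\C^n$ in \eqref{form};
we have $G_0(0)=0$. Let $\rho$ be a character in $V$ with $\rho(H)=S^1$. The
fixed space of $\ker\rho$ is the sum of the coordinate lines whose characters
are powers of $\rho$. There are at most two of these, because the $n$ weights
span a space of dimension $n-1$. So the circle $H/\ker\rho$ acts on this fixed
space with weights $(1)$ or $(1,m)$. These weights are determined by the
dimension, the stabilizers of nonzero points, and the signs that the moment
map takes on the points with each stabilizer. All of these are preserved by
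$G_0$. Hence $V$ and $V'$ contain the same characters with infinite image,
with the same multiplicities.

At most one character remains, say $\rho_1$ in $V$ and $\rho_1'$ in $V'$.
Dividing by the identity component of $H$, we obtain from $G_0$ an orientation
preserving local homeomorphism of $\C\times\R_{\ge0}^{n-1}$ that fixes the
second coordinate. Its restriction to $\C\times\{0\}$ preserves orientation
and intertwines $\rho_1$ and $\rho_1'$. The angle of a rotation is invariant
under such a conjugacy, so $\rho_1=\rho_1'$. When $\rho_1$ is trivial, this
also shows that $\ol h$ preserves the orientation of $\Sigma_\alpha$.
\end{proof}

A painted homeomorphism $f$ is \textbf{smooth} at a point if near that point
it is induced by a $\PhiT$-diffeomorphism. In the model of a nonexceptional
orbit, write $f(b,w)=(b,f_b(w))$. Then $f$ is smooth exactly when $f_b(w)$ is a
smooth function of $(b,w)$ with positive Jacobian in $w$. Indeed, a smooth
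$H$-invariant function is a smooth function of $(z_1,x_2,\dots,x_n,\nu)$;
conversely, we lift $f$ by applying $f_b$ to $z_1$.

Now let the central orbit be exceptional. Let $L$ be the group of orientation
preserving real linear automorphisms of $\C^n$ that commute with $H$ and
preserve $\Phi_H$, and let $R=(L\cap U(n))/H$. The following computation is
from \cite[\S13]{KT2}.

\begin{Lemma}\label{linear}
The group $L/H$ acts faithfully on $Q$ and smoothly deformation retracts onto
$R$. If $\xi=e_i-e_j$, then $R=\SO(3)$, acting in the standard way on each
reduced sphere. Otherwise $R=S^1$, acting by rotating $\vartheta$.
\end{Lemma}

\begin{proof}
Up to sign and order, Schur's lemma gives $L=(S^1)^n$ with the following
exceptions. For $\xi=e_1-e_2$ and $\xi=e_1+e_2$, the first two circles are
replaced by $U(2)$ and $U(1,1)$. For $\xi=2e_1$ and $\xi=me_1$ with $m\ge3$,
the first circle is replaced by $\operatorname{GL}^+(2,\R)$ and $\C^\times$.
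The claims follow by inspection and polar decomposition.
\end{proof}

A form on $M$ is \textbf{basic} if it is invariant and its contractions with
all $\zeta_M$ vanish. It induces a form on $\Sigma$, which we denote by the
same letter.

\begin{Lemma}\label{stokes}
Let $\eta$ be a basic one-form, and let $V$ be a smooth region whose closure in
$M/T$ meets the support of $\eta$ in a compact set. If $d\eta$ is integrable
on $V$, then $\int_Vd\eta=\int_{\del V}\eta$.
\end{Lemma}

\begin{proof}
That compact set contains finitely many exceptional orbits, all with tall
models. Around each, remove the disc bounded by the circle $x=\epsilon\xi$,
and apply Stokes' theorem. A fixed multiple of this circle lifts to a loop in
$\C^n$ of length $O(\sqrt\epsilon)$. So its contribution tends to zero with
$\epsilon$.
\end{proof}

\section{Smoothing at the exceptional orbits}

In this section and the next, $f\colon M/T\to M'/T$ is a painted homeomorphism
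that is smooth near a closed set $C$. To \textbf{adjust $f$ in} an open set $U$
is to replace it by $f\circ k_1$, where $k_t$ is an isotopy of painted
homeomorphisms of $M/T$ that starts at the identity and is the identity
outside a compact subset of $U$.

We will use Alexander's trick. If a homeomorphism $k$ of $\C$ is the identity
outside a disc about $0$, put $k^{[t]}(w)=t\,k(w/t)$ for $0<t\le1$ and
$k^{[0]}=\id$. This isotopy is supported in the same disc, depends
continuously on $k$, and fixes $0$ if $k$ does.

We will also use Riemann maps, an idea that goes back to Kneser \cite{Kn}. Let
$D$ be the open unit disc, and let $f_b\colon\ol D\to\C$ be a continuous family
of orientation preserving embeddings. Its \textbf{Riemann maps} are the
homeomorphisms $\varphi_b\colon\ol D\to f_b(\ol D)$ that are holomorphic on $D$
and agree with $f_b$ at $0$ and $1$. By the theorems of Carath\'eodory and
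Rad\'o \cite[Theorems 2.6 and 2.11]{Po}, they exist and depend continuously on
$b$, uniformly on $\ol D$.

\begin{Lemma}\label{exceptional}
Identify neighborhoods of an exceptional orbit and of its image with open
subsets of $Q\times\fh^0$. Let $B\subset\fh^0$ be a closed cube such that
$\{o\}\times B$ lies in both subsets and in a given open set $U$. Let $B_0$ be
a compact subset of the interior of $B$. Then $f$ can be adjusted in $U\sm C$
so that it becomes smooth near $\{o\}\times B_0$.
\end{Lemma}

\begin{proof}
Write $f(p,\nu)=(f_\nu(p),\nu)$ near $\{o\}\times B$. Let $O$ be the open set of
$\nu\in B$ such that $f$ is smooth at $(o,\nu)$. Choose compact polyhedra
$A_0\subset A_1\subset O$ such that, in $B$, the set $A_0$ is a neighborhood of
$\{\nu\mid(o,\nu)\in C\}$ and $A_1$ is a neighborhood of $A_0$.

\smallskip\noindent\emph{Step 1: linearizing where $f$ is smooth.}
We rescale as in \cite[\S13]{KT2}. Locally in $O$, the maps $f_\nu$ are induced
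by smooth maps $G_\nu$ as in \eqref{form}. These fix $0$, the only point fixed
by $H$. The maps $z\mapsto G_\nu(sz)/s$, for $0\le s\le1$, join $G_\nu$
smoothly to its derivative, which lies in $L$. The induced germs on $Q$ do not
depend on the choice of $G_\nu$. Follow this path by the retraction of
Lemma~\ref{linear}. After reparametrizing, we get a smooth path of germs
$f^s_\nu$, for $\nu\in O$, from $f^0_\nu=f_\nu$ to $f^1_\nu=r(\nu)$, where
$r\colon O\to R$ is smooth.

Let $\kappa\colon B\to[0,1]$ be smooth, supported in $O$, and equal to $1$ on
$A_1$. The germs $f_\nu^{\kappa(\nu)}\circ f_\nu\inv$, extended by the identity
outside $O$, form a smooth painted homeomorphism near all of $\{o\}\times B$.
We use it to change the chart on $M'/T$. So we may assume that $f_\nu=r(\nu)$
near $o$ for $\nu\in A_1$.

From now on we work in a compact neighborhood $W$ of $\{o\}\times B$ in
$Q\times B$. We take it so small that it lies in $U$ and is mapped into the
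chart, that $f_\nu=r(\nu)$ on its part over $A_1$, and that $W\cap C$ lies over
the interior of $A_0$. We will make $f_\nu$ equal to $r'(\nu)$ near
$\{o\}\times B_0$, for a smooth $r'\colon B\to R$, by an adjustment in the
interior of $W$ that is trivial over $A_0$. This will prove the lemma.

\smallskip\noindent\emph{Step 2: short models.}
Take $W=\{|y|\le\epsilon,\ a\le\epsilon,\ \nu\in B\}$. For $a>0$, the map $f$ is
a continuous family of orientation preserving homeomorphisms $f_{(y,a,\nu)}$
of $S^2$. Consider the families
$$ f_{((1-t)y,\ (1-t)a+t\epsilon,\ \nu)},\qquad 0\le t\le1 . $$
By \eqref{pole}, a pole that is exceptional at $y$ is exceptional at $(1-t)y$.
Continuity at $a=0$ is automatic, because those fibers are points and the
moment map of the model is proper. So these families form an isotopy of
painted homeomorphisms of $W$, stationary over $A_1$.

The isotopy ends at the map $\nu\mapsto f_{(0,\epsilon,\nu)}$ from $B$ to the
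group $\mathcal G$ of orientation preserving homeomorphisms of $S^2$ that fix
those poles which are exceptional at $y=0$. There are no such poles exactly
when $\xi=e_i-e_j$. Kneser \cite{Kn} showed that the inclusion of $\SO(3)$ in
the group of orientation preserving homeomorphisms of $S^2$ is a homotopy
equivalence. Evaluation at one or two points gives a fibration over a space
homotopy equivalent to $S^2$. So the five lemma shows that
$R\hookrightarrow\mathcal G$ is a weak homotopy equivalence in every case.
Our map $(B,A_1)\to(\mathcal G,R)$ is therefore homotopic, relative to $A_0$,
to a smooth map $r'\colon B\to R$.

Let $g^t$ be the combined isotopy from $f$ to $r'$. Let $\chi(y,a,\nu)$ be a
cutoff function supported in the interior of $W$ and equal to $1$ near
$\{o\}\times B_0$. The adjustment is $k_t=f\inv\circ g^{t\chi}$.

\smallskip\noindent\emph{Step 3: tall models.}
Write $b=(\mu,\nu)$ with $\mu\in\Phi_H(\C^n)$. After rescaling $w$, we may take
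$W=P\times\{|w|\le3\}$, where $P=\{|\mu|\le\epsilon,\ \nu\in B\}$. We will
shrink $\epsilon$ as needed. Let $\varphi_b$ be the Riemann maps of
$f_b|_{\ol D}$. Then $u_b=f_b\inv\circ\varphi_b$ is a homeomorphism of $\ol D$
that fixes $0$ and $1$. Write $u_b(e^{i\theta})=e^{ig_b(\theta)}$ with
$g_b(0)=0$. Extend $u_b$ by
$$ \varrho e^{i\theta}\mapsto
 \varrho\exp i\big((2-\varrho)g_b(\theta)+(\varrho-1)\theta\big),
 \qquad1\le\varrho\le2, $$
and by the identity for $\varrho\ge2$. Over $A_1$ we have $u_b=\id$.

Since $\varphi_b(0)=0$ when $\mu=0$, the maps $\varphi_b\inv$ are defined on a
fixed disc about $0$. As $P$ is convex, $(\varphi_b\inv)'(0)$ has a continuous
logarithm $\lambda(b)$. Over $A_1$ we have $e^{\lambda(b)}=r(\nu)\inv$. So
there is a smooth function $\theta'\colon B\to\R$ with
$\lambda(b)+i\theta'(\nu)=0$ over $A_0$. Put $r'=e^{i\theta'}$ and
$\psi_b=\varphi_b\inv\circ r'(\nu)$. The formula
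$$ \psi_b^t(w)=t\psi_b(0)+e^{(t-1)(\lambda(b)+i\theta'(\nu))}\,
   \frac{\psi_b(tw)-\psi_b(0)}{t} $$
defines a smooth path of embeddings of a small disc, from the identity to
$\psi_b$. The path is constant over $A_0$, and it fixes $0$ whenever
$f_b(0)=0$. Multiply its generating vector field by a fixed bump function that
has small support and equals $1$ near $0$. Let $v_b$ be the time one flow. It
agrees with $\psi_b$ near $\{\mu=0,\ w=0\}$.

Thus $k_b=u_b\circ v_b$ satisfies $f_b\circ k_b=r'(\nu)$ near
$\{o\}\times B$. It is the identity for $|w|\ge2$ and over $A_0$. It fixes $0$
whenever $f_b$ does, so it fixes every exceptional orbit. The adjustment is
$(b,w)\mapsto(b,k_b^{[t\chi(b)]}(w))$, where $\chi$ is a cutoff function
supported in the interior of $P$ and equal to $1$ near $\{0\}\times B_0$.
\end{proof}

\section{Smoothing away from the exceptional orbits}

Here we smooth families of homeomorphisms of surfaces, one cell at a time.
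This scheme is familiar from smoothing theory; compare \cite{H} for a single
surface and \cite{C} for laminations. We give a direct proof of the version
that we need.

Let $P$ be a compact box of parameters. A family $f_b(w)$ is
\textbf{fiberwise smooth} on an open set if its $w$-derivatives of all orders
exist there and are continuous in $(b,w)$, and its Jacobian in $w$ is positive.

\begin{Lemma}\label{disc}
Let $f_b$, for $b\in P$, be a continuous family of orientation preserving
embeddings of a neighborhood of $\ol D$ in $\C$. Let $A\subset P$ and
$E\subset P\times\del D$ be closed, and suppose that $f$ is fiberwise smooth
near $(A\times\ol D)\cup E$. Then there is a continuous family of
homeomorphisms $k_b$ of $\ol D$, equal to the identity on $P\times\del D$ and
near $(A\times\ol D)\cup E$, such that $f_b\circ k_b$ is fiberwise smooth on
$P\times D$.
\end{Lemma}

\begin{proof}
Choose a closed neighborhood $A'$ of $A$ such that $f$ is fiberwise smooth
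near $A'\times\ol D$, and add $A'\times\del D$ to $E$. Let $\varphi_b$ be the
Riemann maps, and put $v_b=\varphi_b\inv\circ f_b\colon\ol D\to\ol D$.

Near $E$, the family $v$ is fiberwise smooth up to the boundary. To see this,
note that $\log|v_b|$ is continuous, negative inside, zero on $\del D$, and
harmonic for the metric pulled back by $f_b$. Near $E$, this metric depends
continuously on $b$ in the $C^\infty$ topology. Local boundary regularity and
the Schauder estimates \cite[\S\S6.2, 6.4]{GT} bound all derivatives of
$\log|v_b|$ up to the boundary, locally uniformly in $b$. Since the function
is continuous in $b$, so are its derivatives. By Hopf's lemma
\cite[Lemma 3.4]{GT}, its differential does not vanish on the boundary.
Finally, $d\arg v_b=*\,d\log|v_b|$.

Write $v_b(e^{i\theta})=e^{ig_b(\theta)}$ with $g_b(0)=0$. Let $m\ge0$ be a
bump function on $\R$ with integral one. Let $\kappa\colon[0,1]\to[0,1]$ be
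smooth, equal to $0$ near $0$ and to $1$ near $1$. Define
$$ \tilde v_b(\varrho e^{i\theta})=\varrho\exp i\Big((1-\kappa(\varrho))\theta
 +\kappa(\varrho)\int g_b(\theta+(1-\varrho)s)\,m(s)\,ds\Big). $$
Because $g_b$ is strictly increasing, the new angle has positive
$\theta$-derivative for $\varrho<1$. So $\tilde v_b$ is a homeomorphism of
$\ol D$ with the same boundary values as $v_b$. It is fiberwise smooth on
$P\times D$, and up to the boundary near $E$. Put
$k_b=v_b\inv\circ\tilde v_b$. This is the identity on $\del D$, and
$f_b\circ k_b=\varphi_b\circ\tilde v_b$ is fiberwise smooth on $P\times D$.

We next correct $k$ near $E$. There the maps $(1-t)\id+t\,k_b\inv$ fix $\del D$
pointwise, and along $\del D$ their derivatives are triangular with positive
diagonal. So near $E$ they form an isotopy of embeddings. Its generating
vector field vanishes on $\del D$. Multiply this field by a cutoff function
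that equals $1$ near $E$, and integrate. We get a continuous family of
diffeomorphisms of $\ol D$ that fix $\del D$ and equal $k_b\inv$ near $E$.
After composing $k$ on the right with this family, $k$ is the identity
near~$E$.

For $b\in A'$, the $k_b$ are now diffeomorphisms of $D\cong\R^2$ supported
inside a fixed square. By Smale's theorem \cite[Theorem B]{S}, the
diffeomorphisms of a square that are the identity near its boundary form a
contractible space. So there is a homotopy $k_b^t$, for $b\in A'$, from $k_b$
to the identity through such diffeomorphisms. Replace $k_b$ by
$k_b^{\chi(b)}$, where $\chi$ equals $1$ near $A$ and is supported in the
interior of $A'$.
\end{proof}

\begin{Lemma}\label{box}
Let $P\times S$, where $S\subset\C$ is a closed square, be a box in the chart
at a nonexceptional orbit. Suppose that $f$ maps it into such a chart. Let $K$
be a compact subset of its interior $U$ in $M/T$. Then an arbitrarily
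$C^0$-small adjustment in $U\sm C$ makes $f$ smooth near $K$.
\end{Lemma}

\begin{proof}
For $0\le j\le3$, let $C_j$ be the set of points of the box whose distance
from $C\cap(P\times S)$ within their own fiber is at most $(3-j)\delta$. Take
$\delta$ so small that $f$ is smooth near $C_0$. Choose a compact set
$P_0\times\Gamma$ with $K\subset P_0\times\Gamma\subset U$, where $\Gamma$ is a
finite complex of squares of side much less than $\delta$. Let $\Gamma_j$ be
its $j$-skeleton. For $j=0,1,2$ in turn, we make $f$ fiberwise smooth near
$P_0\times\Gamma_j$ by an adjustment in $U\sm C_{j+1}$.

For each open $j$-cell $\tau$, choose a smooth closed disc $D_\tau$ in the
interior of $S$, of diameter less than $\delta$. We take these discs disjoint
from each other and from the other cells of $\Gamma_j$. Since $f$ is already
fiberwise smooth near $P_0\times\Gamma_{j-1}$, we can also arrange that it is
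fiberwise smooth near $P_0\times(\ol\tau\sm\operatorname{int}D_\tau)$.
Identify $D_\tau$ with $\ol D$ and apply Lemma~\ref{disc}, with
$$ E=P_0\times(\tau\cap\del D_\tau),\qquad
   A=\{b\mid\{b\}\times D_\tau\text{ meets }C_{j+1}\}. $$
The hypothesis holds because $A\times D_\tau\subset C_j$. Adjust $f$ by
$k_b^{[t\chi(b)]}$, where $\chi$ equals $1$ near $P_0$ and is supported in the
interior of $P$. This completes step $j$, and moves points by less than
$\delta$.

Now $f$ is fiberwise smooth near $K$ and smooth near $C$. Choose a smooth
cutoff function $\chi$ that equals $1$ near the compact set of points of $K$
where $f$ is not smooth. We take its support compact, inside $U\sm C$, and
inside the set where $f$ is fiberwise smooth. Let
$\tilde f_b=\sum\lambda_i(b)f_{b_i}$, where $\{\lambda_i\}$ is a fine smooth
partition of unity on $P$ and $\lambda_i(b_i)\ne0$. Near the support of $\chi$,
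the family $\tilde f$ is smooth and is fiberwise $C^1$-close to $f$. Hence
$f_b\inv\circ(f_b+t\chi(\tilde f_b-f_b))$ is a compactly supported isotopy of
diffeomorphisms of the fibers. This last adjustment makes $f$ smooth where
$\chi=1$ and keeps it smooth wherever it was smooth.
\end{proof}

\section{Smoothing globally}

We now assemble the local results, first on $M/T$ and then on $M$.

\begin{Proposition}\label{smooth downstairs}
Every painted homeomorphism is isotopic to a smooth one.
\end{Proposition}

\begin{proof}
Suppose that $f$ is smooth near a closed set $C$, and let $K$ be a compact
subset of an open set $U$. We claim that an adjustment in $U\sm C$ makes $f$
smooth near $C\cup K$.

Let $K_j$ be the compact set of exceptional orbits in $K$ whose stabilizers
have dimension at least $j$. By downward induction, suppose that $f$ is smooth
near $K_{j+1}$, and enlarge $C$ to contain a neighborhood of $K_{j+1}$. The
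compact set $K_j\sm\operatorname{int}C$ consists of orbits with
$j$-dimensional stabilizers. In the model at any of them, $K_j$ is contained
in $\{o\}\times\fh^0$. So finitely many sets $\{o\}\times B_0$ as in
Lemma~\ref{exceptional} cover $K_j\sm\operatorname{int}C$. Apply that lemma to
each in turn, adding it to $C$ afterwards. The charts can be fixed in advance,
since the adjustments do not move exceptional orbits.

Once $C$ contains a neighborhood of $K_0$, cover $K\sm\operatorname{int}C$ by
finitely many compact sets as in Lemma~\ref{box}, and treat them in the same
way. We take the adjustments so small that the remaining boxes are still
mapped into their charts. This proves the claim.

Now let $p\colon M/T\to[0,\infty)$ be continuous and proper. Apply the claim to
$K=p\inv[i,i+1]$ and $U=p\inv(i-\frac13,i+\frac43)$, with $C$ empty, for all
even $i$. These open sets are disjoint and locally finite, so the adjustments
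can be made simultaneously. Then do the same for all odd $i$, taking for $C$
the union of the compact sets already treated.
\end{proof}

To pass to $M$ we use two known results. The first is Palais' covering
homotopy theorem \cite[Theorem II.7.3]{B}: if a homotopy $M/T\to M'/T$
preserves stabilizers and starts at a map induced by an equivariant map, then
it is covered by an equivariant homotopy starting at that map. The second is
due to Haefliger and Salem \cite{HS} (see \cite[Theorem 4.12]{KT1}): an
equivariant diffeomorphism that preserves every orbit has the form
$m\mapsto\lambda(m)\cdot m$, for a smooth invariant function $\lambda$ with
values in $T$.

\begin{Proposition}\label{smooth upstairs}
Every $\PhiT$-homeomorphism is isotopic to a $\PhiT$-diffeomorphism.
\end{Proposition}

\begin{proof}
Let $h$ be a $\PhiT$-homeomorphism. By Lemma~\ref{labels} and
Proposition~\ref{smooth downstairs}, $\ol h$ is isotopic to a smooth painted
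homeomorphism. Cover this isotopy by Palais' theorem. The covering maps are
proper bijections, so they form an isotopy of $\PhiT$-homeomorphisms. Thus we
may assume that $\ol h$ is smooth.

Let $U=\{|z|<\epsilon,\ |\nu|<\epsilon\}$ be a model neighborhood on which
$\ol h$ lifts to a $\PhiT$-diffeomorphism $g$. Then $k=g\inv\circ h$ preserves
each orbit in $U$. Since $U/T$ is contractible and $\fh^\perp\to T/H$ is a
covering,
$$ k([t,z,\nu])=[t\exp\theta_0(z,\nu),G(z,\nu),\nu], $$
where $\theta_0$ is a continuous invariant function to $\fh^\perp$ and
$G(z,\nu)\in H\cdot z$. On the connected set $\{z_j\ne0\}$, the ratio $G_j/z_j$
is an invariant function with values in $\rho_j(H)$. If $\rho_j(H)$ is finite,
the ratio is constant. Otherwise the quotient of this set is contractible. In
both cases $G_j=e^{i\theta_j}z_j$, with $\theta_j$ continuous and invariant on
$\{z_j\neq0\}$.

Let $U^*$ be the connected dense set where no $z_j$ vanishes. After composing
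$g$ with an element of $H$, we may assume that
$\theta=(\theta_1,\dots,\theta_n)$ vanishes at one point of $U^*$. Then
$\theta$ takes values in $\fh$ on $U^*$. For a smooth invariant real function
$u$ on $U$, put
$$ k^u([t,z,\nu])=
 [t\exp(u\theta_0),\,(e^{iu\theta_1}z_1,\dots,e^{iu\theta_n}z_n),\,\nu]. $$
This is a homeomorphism of $U$, with inverse $k^{-u}$. On $U^*$ it is the
action of $\exp u(\theta_0+\theta)\in T$, so it preserves each orbit.

If $k$ is a diffeomorphism near an orbit, then so is $k^u$. Indeed, by the
theorem of Haefliger and Salem, $k$ is the action of $\exp\zeta$ on a small
tube around that orbit, for a smooth invariant $\ft$-valued function $\zeta$.
The intersection of the tube with $U^*$ is connected and the action on it is
free. So $\theta_0+\theta-\zeta$ is constant there, and $\theta_0+\theta$
extends smoothly over the tube.

Let $\chi$ be an invariant cutoff function with compact support in $U$. The
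isotopy $g\circ k^{1-t\chi}$ does not change $\ol h$. Its final map is a local
diffeomorphism wherever $h$ was one, and also on the interior of $\{\chi=1\}$.
Repeat this over a locally finite family of sets $U$ for which these interiors
cover $M$. Each point has an invariant neighborhood that is affected only
finitely often, so the isotopies can be concatenated.
\end{proof}

\section*{Part II: Moser's method without properness}

\section{Periods and primitives}

In this section we convert equality of periods into the existence of a
primitive for which Stokes' formula holds on noncompact regions.

\begin{Lemma}\label{invariance}
Let $h_t$ be an isotopy of $\PhiT$-homeomorphisms. If $h_0$ preserves periods,
then so does $h_1$.
\end{Lemma}

\begin{proof}
The isotopy induces an isotopy $Z\to Z'$ and a homeomorphism
$[0,1]\times\Sigma\to[0,1]\times\Sigma'$. In particular, it induces a proper
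homotopy $\Sigma\to\Sigma'$. Let $V$ be a region. If $p$ belongs to exactly one
of $\ol h_0(V)$ and $\ol h_t(V)$, then the path $s\mapsto\ol h_s\inv(p)$ meets
the frontier of $V$. So the sets $\ol h_t(V)$ agree outside the compact set
swept out by that frontier. Hence either all or none of them are finite, and
in the first case they lie in a single finite region. The prism operators
therefore give a chain homotopy between the maps that $h_0$ and $h_1$ induce
on triples, and $h_{0*}=h_{1*}$ on $\cH(M)$.
\end{proof}

For the rest of Part II we fix $M$, its orientation, the action, and $\Phi$.
These determine $Z$ and the oriented surface $\Sigma$. An
\textbf{admissible form} is an invariant symplectic form with this moment map
and orientation. We write $\sigma_i$ for the area form on $\Sigma$ induced by
an admissible form $\omega_i$. The difference of two admissible forms is
basic.

\begin{Definition}\label{balanced}
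A triple $(\omega_0,\omega_1,\beta)$ is \textbf{balanced} if $\omega_0$ and
$\omega_1$ are admissible, $\beta$ is a basic one-form with
$d\beta=\omega_1-\omega_0$, and
$$ \int_V\sigma_1=\int_V\sigma_0+\int_{\del V}\beta $$
for every smooth region $V$. Both sides are allowed to be infinite.
\end{Definition}

\begin{Proposition}\label{find beta}
Let $\omega_0$ and $\omega_1$ be admissible forms with the same finite regions
and the same periods. Then there is a $\beta$ such that
$(\omega_0,\omega_1,\beta)$ is balanced.
\end{Proposition}

\begin{proof}
The periods of the cycles $(e,0,0)$ show that $\omega_1-\omega_0=d\beta_0$. By
averaging, we take $\beta_0$ invariant. Consider the vector space of pairs
$(\gamma,c)$, where $\gamma$ is a smooth $1$-cycle in $Z$ and $c$ is a smooth
locally finite $2$-chain in a finite region with $\del c=q\gamma$. On it,
define
$$ \Lambda(\gamma,c)=\int_c(\sigma_1-\sigma_0)-\int_\gamma\beta_0 . $$
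If $\gamma=-\del e$ in $M$, then $\Lambda(\gamma,c)$ is the difference of the
two periods of $(e,\gamma,c)$, which is zero. So $\Lambda$ is a linear function
of $[\gamma]$, defined on a subspace of $H_1(M;\R)$. Extend it to all of
$H_1(M;\R)$ and represent it by a closed invariant one-form $\beta_1$. Then
$\beta=\beta_0+\beta_1$ satisfies
\begin{equation}\label{pairs}
\int_\gamma\beta=\int_c(\sigma_1-\sigma_0)\quad\text{for all pairs }(\gamma,c).
\end{equation}

For $\zeta\in\ell$, the function $\beta(\zeta_M)$ is locally constant, since its
differential is $-\iota(\zeta_M)d\beta=0$. Apply \eqref{pairs} to a loop
$\gamma(t)=\exp(t\zeta)\cdot m$ in a free orbit and the constant $2$-simplex
$c$. This gives $\beta(\zeta_M)=0$, so $\beta$ is basic.

Let $V$ be a smooth region. If it is infinite, there is nothing to prove. If
it is finite, let $c$ be a triangulation of $V$. The bundle $Z\to\Sigma$ has
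connected fibers, so $\del c$ lifts to a cycle $\gamma$. Now \eqref{pairs} is
the required identity.
\end{proof}

\section{Cutting off a primitive}

The Moser vector field of a balanced triple need not be complete. In this
section we break the primitive into compactly supported pieces, whose vector
fields are.

Let $\Omega$ be the sum of an admissible form $\omega$ and a basic two-form.
We say that $\Omega$ is \textbf{positive} at $m$ if it is nondegenerate there
and induces the given orientation. This is an open condition. The next lemma
is a pointwise form of \cite[Lemma 3.6]{KT1}.

\begin{Lemma}\label{convex}
Positivity of $\Omega$ at $m$ is a convex condition that depends only on the
restriction of $\Omega$ to $\ker d\Phi_m$. If the orbit of $m$ is
nonexceptional, it is equivalent to positivity of the induced form on
$\Sigma$.
\end{Lemma}

\begin{proof}
In the model, $T_mM=\ft/\fh\oplus\C^n\oplus\fh^0$, and the first two summands
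form $\ker d\Phi_m$. Under $\Omega$, the first summand is orthogonal to the
first two and pairs with the third as it does under $\omega$. So $\Omega$ is
positive exactly when its restriction to $\C^n$ is. Differentiate the identity
$\iota(\zeta_M)(\Omega-\omega)=0$ at $m$, for $\zeta\in\fh$. This shows that
every coordinate line with nonzero weight lies in the kernel of
$\Omega-\omega$. At most one weight is zero. If none is, then $\Omega$ is
positive. Otherwise, $\Omega$ is positive exactly when it is positive on the
line of weight zero.
\end{proof}

\begin{Lemma}\label{cutoff}
Let $(\omega_0,\omega_1,\beta)$ be balanced, and let $K\subset M$ be compact and
invariant. Then there is a compactly supported basic one-form $\eta$ such that
$\eta=\beta$ near $K$ and $\omega_0+d\eta$ is admissible. Moreover,
$(\omega_1,\omega_0+d\eta,\eta-\beta)$ is balanced.
\end{Lemma}

\begin{proof}
Fix $\alpha\in\Phi(K)$. We first find a compactly supported basic form
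$\eta_\alpha$, equal to $\beta$ near $K$, such that $\omega_0+d\eta_\alpha$ is
positive along $\Phi\inv(\alpha)$.

Remove the isolated points from the reduced space at $\alpha$. In the
remaining topological surface, choose a compact subsurface $N$ whose interior
contains all orbits from $K$ and whose boundary is a smooth curve in
$\Sigma_\alpha$. Choose a compactly supported smooth invariant function
$\chi\colon M\to[0,1]$ that equals $1$ near $K$ and near $N$. Its support
contains finitely many exceptional orbits of level $\alpha$. By composing
$\chi$ with a function that is locally constant near its values on these
orbits, we arrange that $\chi$ is constant near each of them.

Put $\Omega=\omega_0+d(\chi\beta)$. This form equals $\omega_1$ near $K$ and
$N$, and equals $\omega_0$ outside a compact set. Near each exceptional orbit
of level $\alpha$ it is a convex combination of the two, so it is positive
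there. Hence the induced form $\ol\Omega$ on $\Sigma_\alpha$ is positive outside
a compact subset $X$ of $\Sigma_\alpha\sm N$.

Let $V$ be the closure in $\Sigma_\alpha$ of one of the finitely many components
of $\Sigma_\alpha\sm N$ that meet $X$. It is a smooth region. By
Lemma~\ref{stokes} and the balance condition,
$$ \int_V\ol\Omega=\int_V\sigma_0+\int_{\del V}\beta
   =\int_V\sigma_1\in(0,\infty]. $$
So the interior of $V$ contains a compact connected subsurface $V'$ that
contains $X\cap V$ in its interior and satisfies $\int_{V'}\ol\Omega>0$. Choose
a positive form on $V'$ that has this integral and equals $\ol\Omega$ near
$\del V'$. It can be written as $\ol\Omega+d\kappa_V$, with $\kappa_V$ supported
in the interior of $V'$.

Using a partition of unity and the charts $(b,w)$, extend $\kappa_V$ to a
compactly supported basic form on $M$ that vanishes near $K$ and near the
exceptional orbits and induces $\kappa_V$ on $\Sigma_\alpha$. By
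Lemma~\ref{convex}, $\eta_\alpha=\chi\beta+\sum_V\kappa_V$ is as required.

The set where $\omega_0+d\eta_\alpha$ fails to be positive is compact. Its
moment image therefore misses a neighborhood $O_\alpha$ of $\alpha$. Cover
$\Phi(K)$ by finitely many sets $O_{\alpha_i}$. Choose smooth functions
$\lambda_i\ge0$, supported in $O_{\alpha_i}$, whose sum is at most $1$ and
equals $1$ near $\Phi(K)$. Regard them as functions on $M$, and put
$\eta=\sum\lambda_i\eta_{\alpha_i}$. The forms $d\lambda_i$ vanish on
$\ker d\Phi$, so on this kernel
$$ \omega_0+d\eta=\Big(1-\sum\lambda_i\Big)\omega_0
   +\sum\lambda_i\,(\omega_0+d\eta_{\alpha_i}). $$
By Lemma~\ref{convex}, $\omega_0+d\eta$ is admissible.

On $\Sigma$, the form $d\eta$ is the difference of two reduced area forms, so it
is integrable on every region. By Lemma~\ref{stokes},
$(\omega_0,\omega_0+d\eta,\eta)$ is balanced. Combining this with the balance
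condition for $(\omega_0,\omega_1,\beta)$ gives the last claim.
\end{proof}

We now work along an exhaustion, as Greene and Shiohama do \cite{GrS}, and
correct the two forms alternately.

\begin{Proposition}\label{moser}
If $(\omega_0,\omega_1,\beta)$ is balanced, then there is a
$\PhiT$-diffeomorphism $k$ of $M$, isotopic to the identity, with
$k^*\omega_1=\omega_0$.
\end{Proposition}

\begin{proof}
Put $\beta_1=\beta$. Given a balanced triple $(\omega_{i-1},\omega_i,\beta_i)$
and a compact invariant set $K_i$, let $\eta_i$ be the form given by
Lemma~\ref{cutoff}, and put
$$ \omega_{i+1}=\omega_{i-1}+d\eta_i,\qquad\beta_{i+1}=\eta_i-\beta_i . $$
Then $(\omega_i,\omega_{i+1},\beta_{i+1})$ is balanced. Choose $K_{i+1}$ to
contain $K_i$ and the support of $\eta_i$ in its interior, and so that the
$K_i$ exhaust $M$.

The form $\beta_{i+1}$ vanishes near $K_i$, and hence so does $\eta_{i+1}$. So
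for $i\geq2$ the support of $\eta_i$ lies in $K_{i+1}\sm K_{i-1}$. Each of the
sums
$$ \eta_{\rm odd}=\eta_1+\eta_3+\cdots,\qquad
   \eta_{\rm even}=\eta_2+\eta_4+\cdots $$
is therefore locally finite, and its terms have disjoint compact supports.
Since $\omega_{i+1}=\omega_i$ near $K_i$, the forms $\omega_i$ stabilize on
every compact set. Their limit is the admissible form
$$ \omega_\infty=\omega_0+d\eta_{\rm odd}=\omega_1+d\eta_{\rm even}. $$

By Lemma~\ref{convex}, $\Omega_t=\omega_0+t\,d\eta_{\rm odd}$ is admissible for
$0\le t\le1$. Define $X_t$ by $\iota(X_t)\Omega_t=-\eta_{\rm odd}$. This vector
field is invariant, and it preserves $\Phi$ because $\eta_{\rm odd}$ is basic.
It is supported in a fixed locally finite union of disjoint compact sets, so
it is complete. Its time one flow pulls $\omega_\infty$ back to $\omega_0$. In
the same way, $\eta_{\rm even}$ gives a flow that pulls $\omega_\infty$ back to
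$\omega_1$. Compose the first with the inverse of the second.
\end{proof}

This completes the proof of Theorem~\ref{main}.

\begin{proof}[Proof of Corollary \ref{infinite}]
Necessity follows from homotopy invariance. For sufficiency, we may assume by
Proposition~\ref{smooth upstairs} that $h$ is a diffeomorphism. In the Cartan
model, equality of the two classes says that $h^*\omega'-\omega=d\beta$ with
$\beta$ basic. For both forms, a region is finite exactly when its closure in
$M/T$ is compact. So $(\omega,h^*\omega',\beta)$ is balanced, by
Lemma~\ref{stokes}, and Proposition~\ref{moser} applies.
\end{proof}

\section*{Part III: Reading the invariants from $M/T$}

\section{Lifting a painted homeomorphism}

In this section we prove Theorem~\ref{quotient}. We use the following case of
\cite[Proposition 4.2]{KT1}. Suppose that two complexity one spaces have the
same Duistermaat--Heckman measure, and that their quotients deformation
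retract onto regular reduced spaces. Then every smooth painted homeomorphism
of the quotients lifts to a $\PhiT$-diffeomorphism.

\begin{proof}[Proof of Theorem \ref{quotient}]
Only sufficiency needs proof. By Proposition~\ref{smooth downstairs}, we may
assume that the painted homeomorphism $f$ is smooth. An isotopy does not
change the correspondence between components of reduced spaces, so $f$ still
preserves their areas.

As in \cite[\S4]{KT1}, the local lifts of $f$ differ by smooth invariant
$T$-valued functions. By the exponential sequence, these define a class in
$H^2(M/T;\ell)$ whose vanishing is equivalent to the existence of a global
lift. Let $F$ be a compact regular component of a reduced space. Its preimage
$\tilde F$ is a compact component of a fiber of $\Phi$, along which $\Phi$ is a
submersion. So it has an invariant neighborhood of the form
$(\text{ball})\times\tilde F$, on which $\Phi$ is the projection. This
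neighborhood and the corresponding subset of $M'$ are complexity one spaces.
Their reduced areas agree, hence so do their Duistermaat--Heckman measures.
Thus $f$ lifts near $F$, and the class vanishes on $F$. By (b), $f$ lifts to a
$\PhiT$-diffeomorphism $g$.

Put $\omega_0=\omega$ and $\omega_1=g^*\omega'$. The closed basic form
$\omega_1-\omega_0$ has integral zero over every such $F$. Basic forms compute
the real cohomology of the quotient (see \cite[Remark 3.4]{KT1}). So, by (b),
$\omega_1-\omega_0=d\beta$ with $\beta$ basic.

By Proposition~\ref{moser}, it remains to check that this triple is balanced.
Let $V$ be a smooth region in a single component $F$ of a reduced space. If
$V$ is relatively compact in $F$, apply Lemma~\ref{stokes} to $V$. If its
complement is relatively compact, apply that lemma to the complement and use
the equality of the total areas. In the remaining case $F$ has at least two
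ends and $V$ contains a neighborhood of one of them, less its exceptional
orbits. By (a), both areas of $V$ are then infinite.
\end{proof}

\section{Proper moment maps}\label{sec:proper}

We end by comparing our results with \cite{KT2}. For a tall complexity one
space with moment image $\Delta$, the quotient is homeomorphic over $\Delta$ to
$\Delta\times F$, where $F$ is a closed surface \cite[Proposition 2.2]{KT2}.
So conditions (a) and (b) hold. The painting is the resulting map from the set
of exceptional orbits to $F$. It is considered up to orientation preserving
homeomorphisms of $F$ (see \cite[\S1]{KT3}) and homotopies that keep the orbits
over each $\alpha$ apart.

\begin{Remark}
Two such spaces with the same moment image have equivalent paintings exactly
when their quotients are painted homeomorphic. One direction is contained in
the proposition just cited. For the other, we extend a homotopy of paintings
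to $\Delta\times F$. Locally over $\Delta$, Tietze's theorem extends the painted
points to finitely many distinct points of $F$ that depend continuously on
$(t,\alpha)$. Put $t_i=\min(1,i\epsilon)$, for a sufficiently small continuous
function $\epsilon>0$ on $\Delta$. Bump functions on $F$ and a partition of
unity on $\Delta$ give $C^1$-small vector fields on $F$, continuous in $\alpha$
and zero where $t_i=1$, whose Riemannian exponentials carry the painted points
at time $t_i(\alpha)$ to those at time $t_{i+1}(\alpha)$. The composition of
these diffeomorphisms is locally finite and gives the painted homeomorphism.
\end{Remark}

The \textbf{tall part} of a complexity one space is the union of the moment
fibers that contain more than one orbit. Theorem~\ref{quotient} also yields
the statement anticipated in the introduction of \cite{KT2}.

\begin{Corollary}
Two complexity one spaces over the same convex open set are isomorphic if and
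only if they have the same Duistermaat--Heckman measure and the quotients of
their tall parts are painted homeomorphic. In particular, they are isomorphic
if their tall parts are.
\end{Corollary}

\begin{proof}
We prove sufficiency. The common moment image $\Delta$ is the support of the
measure. It is convex, the fibers are connected, and $\Phi\colon M\to\Delta$ is
open \cite{LMTW}. By \eqref{area}, the reduced area is continuous on $\Delta$.
Up to a constant factor it is the density of the measure, so it is the same
function for $M$ and $M'$. Its zero set $\Delta_0\subset\del\Delta$ consists of
the values whose reduced space is a point. By properness, the given painted
homeomorphism extends over $\Delta_0$ to a homeomorphism $M/T\to M'/T$.

We check that it preserves labels over a point of $\Delta_0$, which we take to
be the origin. Near this value, $M$ coincides with a short model. Extend the
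inclusion $H\to T$ to a homomorphism $(S^1)^n\to T$, and let $m_j\in\ft$ be the
image of $e_j$ under its derivative. The label is equivalent to the list of
pairs $(m_j,\xi_j)$, up to order, the sign of $\xi$, and the shears
$m_j\mapsto m_j+\xi_jm$ with $2\pi m\in\ell$. Likewise, the labels of the two
poles at $y=0$ give the sublists indexed by $J_+\cup J_0$ and $J_-\cup J_0$,
each up to a shear.

These two labels are determined by the tall part near the origin. The
exceptional ones are the labels of exceptional orbits with maximal
stabilizers. A nonexceptional one is the label with the largest stabilizer
among nonexceptional orbits. Finally, the reduced area is
$$ 2\pi a=2\pi\min_{j\in J_+,\,k\in J_-}
   \Big\langle\alpha,\frac{m_j}{|\xi_j|}+\frac{m_k}{|\xi_k|}\Big\rangle . $$
A nontrivial shear of one sublist alone would add a nonzero linear function to
this. So the labels of $M$ and $M'$ at the origin agree.

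Condition (a) is clear, and so is (b) if $\Delta_0$ is empty. Otherwise, the
quotient is a locally trivial bundle over the connected set
$\Delta\sm\Delta_0$, and the short models show that its fiber is a sphere. For
the proper map $M/T\to\Delta$, the first higher direct image of a constant
sheaf therefore vanishes. The second is locally constant off $\Delta_0$ and has
zero stalks on $\Delta_0$, so it has no nonzero global sections. Since $\Delta$
is contractible, the Leray spectral sequence gives $H^2(M/T)=0$. Now apply
Theorem~\ref{quotient}.
\end{proof}

\end{document}
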